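\documentclass{article}
\usepackage{times,amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Ev}{\mathcal{E}}
\newcommand{\Cv}{\mathcal{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem*{nota}{Notation}

\begin{document}

\title{Ellipsoids maximize the probability of convex position}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The probability that $n$ independent uniform points of a convex body in $\R^d$ are in convex
position is an affine invariant of the body. For every $d\geq2$ and every $n\geq d+2$, we prove
that it is largest for ellipsoids and for no other body. The same is true of each factorial moment
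of the number of vertices of the convex hull, and of the expected number of holes of each size.
\end{abstract}

\section{Introduction}

Let $d\geq 2$ and let $K\subset\R^d$ be a convex body, that is, a compact convex set with nonempty
interior. Let $Z_1,\ldots,Z_n$ be independent points, each uniformly distributed in $K$. Points are
said to be in convex position if none of them lies in the convex hull of the others. Set
$$p_n(K)=\Pb(Z_1,\ldots,Z_n\text{ are in convex position}).$$
This equals $1$ when $n\leq d+1$. For $d=2$ and $n=4$, finding it is Sylvester's four point problem.
The subject of this paper is the inequality
\begin{equation}\label{main}
p_n(K)\leq p_n(\Ball),
\end{equation}
where $\Ball$ is the unit ball of $\R^d$.

\begin{defn}
A convex body $K\subset\R^d$ is an extremizer for $p_n$ if $p_n(K)\geq p_n(K')$ for every convex
body $K'\subset\R^d$.
\end{defn}

In 1917 Blaschke \cite{Bl} proved that among planar convex bodies $p_4$ is largest for ellipses and
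smallest for triangles. Groemer \cite{G73} proved \eqref{main} for $n=d+2$ in all dimensions.
Marckert and Rahmani \cite{MR} obtained both of Blaschke's bounds for five points in the plane, and
conjectured that they hold for every $n$. B\'ar\'any \cite{Ba} expressed
$\lim n^2p_n(K)^{1/n}$, for $d=2$, through the largest affine perimeter of a convex subset of $K$.
Together with the affine isoperimetric inequality this gives \eqref{main} in the plane once $n$
exceeds a threshold depending on $K$. Exact formulas for $p_n$ are due to Valtr for parallelograms
and triangles \cite{V95,V96}, and to Marckert for the disk \cite{Ma}.

As far as we know, $n=d+2$ and $(d,n)=(2,5)$ are the only cases in which the extremizers had been
found. We find them in all cases.

\begin{thm}\label{mainthm}
Let $d\geq2$ and $n\geq d+2$. Every convex body $K\subset\R^d$ satisfies \eqref{main}, and $K$ is an
extremizer for $p_n$ if and only if it is an ellipsoid.
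\end{thm}

For $d=2$ this is the upper bound in the conjecture of \cite{MR}. We prove nothing about the
conjectured lower bound by triangles. Since invertible affine maps preserve both uniform
distributions and convex position, an affine class is the most that can be singled out.

The plan of the proof is taken from Flock's determination of the extremizers of the endpoint
$k$-plane transform inequality \cite{Fl}, which builds on work of Christ \cite{Ch}. There, the
horizontal coordinates in a multilinear integral are frozen, so that the inner integral obeys a
rearrangement inequality. An extremizer must give equality for almost every choice of the frozen
coordinates. These are then chosen so as to make most of the factors redundant, and what remains
shows that the centers of the vertical cross sections depend affinely on the base point. The
resulting skew reflections force ellipsoidal symmetry. For random points, freezing the horizontal
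coordinates goes back to Blaschke.

Two obstacles arise in carrying out this plan. The first is that the inequality of Brascamp, Lieb,
and Luttinger \cite{BLL} used in \cite{Fl} does not apply. The heights that put the points in convex
position form a union of convex cones, one for each way of dividing the points between the top and
the bottom of the hull. The union is not convex, and the individual cones are not symmetric. In
\S2.1 we show that the sum of their contributions is a single mixed volume in a space of twice the
dimension, to which the Alexandrov--Fenchel theory applies. This identity is the main new
ingredient. The division into top and bottom is used in the plane in \cite{MR}. Reading a sum as a
mixed volume in order to prove log-concavity is an idea of Stanley \cite{St}, and our identity was
suggested by the orthant decomposition of a difference of anti-blocking polytopes in \cite{CFS}.

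The second obstacle is that the cases of equality in the Alexandrov--Fenchel inequality are
delicate. We avoid them through the choice of the frozen coordinates. This is done in \S2.3 for
$d\geq3$, where it reduces the question to the kind of strict convexity used by Groemer \cite{G74},
and in \S2.4 for $d=2$, where a limiting configuration is needed. The proof is completed in \S2.5.

The argument also applies when only some of the points are required to be vertices. Let $f_0$ be the
number of vertices of the convex hull of $Z_1,\ldots,Z_n$. In Section 3 we deduce:

\begin{thm}\label{momthm}
Let $n\geq d+2$ and $1\leq k\leq n$. Among convex bodies in $\R^d$, the moment $\Ex\binom{f_0}{k}$
is maximized by ellipsoids and only by ellipsoids.
\end{thm}

The case $k=1$ is Groemer's theorem \cite{G74} on the expected volume of a random polytope, combined
with Efron's identity \cite{Ef}.

Section 4 adds a bound on the size of the hull. Let $V_r$ be the $r$-th intrinsic volume, so that
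$V_d$ is volume, and write $[z_1,\ldots,z_n]$ for the convex hull of $z_1,\ldots,z_n$.

\begin{thm}\label{jointthm}
Let $n\geq d+1$, $0\leq k\leq n$, $1\leq r\leq d$ and $v>0$. Among convex bodies of a given volume,
balls maximize
$$\Pb\big(Z_1,\ldots,Z_k\text{ are vertices of }[Z_1,\ldots,Z_n]\text{ and }
V_r([Z_1,\ldots,Z_n])\leq v\big).$$
\end{thm}

For $k=0$ this is contained in the stochastic dominance theorem of Paouris and Pivovarov \cite{PP}.
An $m$-hole of the sample is a set of $m$ sample points in convex position whose hull contains no
other sample point. See \cite{BSV} for the asymptotics of the expected number of holes.

\begin{thm}\label{holethm}
Let $n\geq d+2$ and $d+1\leq m\leq n$. Among convex bodies in $\R^d$, the expected number of
$m$-holes of $Z_1,\ldots,Z_n$ is maximized by ellipsoids and only by ellipsoids.
\end{thm}

\begin{nota}
Lebesgue measure in any dimension is written $|\cdot|$. For a finite set $A$, vectors in $\R^A$ are
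compared coordinatewise, and $\R^\emptyset$ is a single point of measure one. The centered ball with
the volume of $K$ is $K^*$, and the Steiner symmetral of $K$ in the direction of a unit vector
$\theta$ is $K^\theta$.

Once $\theta$ is fixed we write points of $\R^d$ as $(x,y)$, with $x\in\theta^\perp=\R^{d-1}$
horizontal and $y\in\R$ vertical. Points of $\R^m$ are in general position if any $m+1$ of them are
affinely independent. Log-concave functions are allowed to vanish. For a function $h$ on $[-1,1]$
we put $\delta^2h=h(1)+h(-1)-2h(0)$.
\end{nota}

\section{Convex position in a convex body}

We will use four classical theorems, in the following forms.

\begin{thm}[Minkowski; Alexandrov and Fenchel, {\cite[\S5.1, \S7.4]{Sc}}]\label{AF}
Let $N\geq1$ and fix nonempty compact convex sets $S_1,\ldots,S_N\subset\R^{2N}$. For every nonempty
compact convex $C\subset\R^{2N}$, the volume $|C+\sum_i s_iS_i|$ is a polynomial in
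$s\in[0,\infty)^N$. Let $M(C)$ be the coefficient of $s_1\cdots s_N$, which is $(2N)!/N!$ times the
mixed volume $V(C[N],S_1,\ldots,S_N)$. Then $M$ is nonnegative and nondecreasing under inclusion,
and for $0\leq\lambda\leq1$,
$$M((1-\lambda)C+\lambda C')^{1/N}\geq(1-\lambda)M(C)^{1/N}+\lambda M(C')^{1/N}.$$
\end{thm}

\begin{thm}[Pr\'ekopa, \cite{Pr}]\label{Prek}
If $G$ is log-concave on $\R\times\R^m$, then $t\mapsto\int G(t,w)\,dw$ is log-concave.
\end{thm}

\begin{thm}[Rogers and Shephard, \cite{RS}, \cite{Sh}]\label{shadow}
For fixed $x_1,\ldots,x_m\in\R^{d-1}$ and $1\leq r\leq d$, the function
$y\mapsto V_r([(x_1,y_1),\ldots,(x_m,y_m)])$ is convex on $\R^m$.
\end{thm}

\begin{thm}[Gross, see {\cite[\S10.3]{Sc}}]\label{Gross}
For every convex body $K$ there is a sequence of bodies, each obtained from $K$ by finitely many
Steiner symmetrizations, that converges to $K^*$ in the Hausdorff metric.
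\end{thm}

All of our results concern one family of events. Fix $n\geq d+1$, $0\leq k\leq n$, $1\leq r\leq d$
and $v\in(0,\infty]$.

\begin{defn}
Let $\Ev$ be the set of $z\in(\R^d)^n$ such that $z_i\notin[z_l:l\neq i]$ for every $i\leq k$ and
$V_r([z_1,\ldots,z_n])\leq v$. Put
$$Q(K)=\Pb\big((Z_1,\ldots,Z_n)\in\Ev\big)=|K|^{-n}\,|\Ev\cap K^n|.$$
\end{defn}

The Borel set $\Ev$ is preserved when an isometry is applied to all $n$ points. If $v=\infty$, it is
preserved by every invertible affine map. The rest of this section is devoted to the next statement.

\begin{prop}\label{goal}
Every convex body satisfies $Q(K)\leq Q(K^*)$. If $v=\infty$, $k\geq1$, $n\geq d+2$ and
$Q(K)=Q(K^*)$, then $K$ is an ellipsoid.
\end{prop}

\begin{proof}[Proof of Theorem \ref{mainthm} assuming Proposition \ref{goal}]
Take $k=n$ and $v=\infty$, so that $Q=p_n$. By affine invariance $p_n$ has the value $p_n(\Ball)$ on
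every ellipsoid, and in particular on $K^*$. The two assertions of the proposition now give the
theorem.
\end{proof}

\subsection{Direct symmetrization}

Fix a direction $\theta$, and let $\Omega\subset\R^{d-1}$ be the interior of the projection of $K$.
Write the chord of $K$ above $x\in\Omega$ as $[c(x)-\rho(x),c(x)+\rho(x)]$. The functions $\rho+c$
and $\rho-c$ are concave, so $c$ and $\rho$ are continuous on $\Omega$. Also $\rho>0$. For
$|t|\leq1$ the functions $\rho\pm tc$ are convex combinations of $\rho+c$ and $\rho-c$. Hence
$$K_t=\{(x,y):x\in\Omega,\ |y-tc(x)|\leq\rho(x)\}$$
is convex. The closures of $K_1$ and $K_0$ are $K$ and $K^\theta$, and $K_{-t}$ is the mirror image
of $K_t$.

Call $x=(x_1,\ldots,x_n)\in\Omega^n$ generic if its entries are in general position in $\R^{d-1}$.
Generic tuples form an open set of full measure in $\Omega^n$. Set
$$F_x(t)=\big|\{y\in\R^n:((x_i,y_i))_{i=1}^n\in\Ev\cap K_t^n\}\big|.$$
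The reflection $y\mapsto-y$ shows that $F_x$ is even, and Fubini's theorem gives
\begin{equation}\label{fubini}
|K|^n\big(Q(K^\theta)-Q(K)\big)=\int_{\Omega^n}\big(F_x(0)-F_x(1)\big)\,dx .
\end{equation}

\begin{prop}\label{logconc}
For every generic $x$, the function $F_x$ is log-concave on $[-1,1]$. Consequently
$F_x(1)\leq F_x(0)$, and $Q(K)\leq Q(K^\theta)$.
\end{prop}

The proof needs some preparation. Fix a generic $x$ and put $D=[x_1,\ldots,x_n]$. Let
$$I=\{i\leq k:x_i\text{ is not a vertex of }D\},\qquad J=\{1,\ldots,n\}\setminus I.$$
If $x_i$ is a vertex of $D$, then $(x_i,y_i)$ lies outside the hull of the other points whatever the
heights are. So the vertex conditions in $\Ev$ matter only for $i\in I$. We freeze the remaining
heights, writing $w=(y_l)_{l\in J}$. Then
$$F_x(t)=\int_{\R^J}G(t,w)\,dw,$$
where $G(t,w)$ is the measure of the set of $(y_i)_{i\in I}$ for which the $n$ points belong to
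$\Ev\cap K_t^n$. Dependence on $t$ and $w$ will often be suppressed.

\begin{defn}
Let $A\subset I$ and $a\in\R^A$. Put $y_l=a_l$ for $l\in A$ and $y_l=w_l$ for $l\in J$. For
$\xi\in D$ define
\begin{equation}\label{env}
U_Aa(\xi)=\max\Big\{\sum_{l\in A\cup J}\lambda_ly_l:\ \lambda_l\geq0,\
\sum\lambda_l=1,\ \sum\lambda_lx_l=\xi\Big\},
\end{equation}
and define $L_Aa(\xi)$ as the corresponding minimum. The vector $a$ is upper if $U_Aa(x_i)=a_i$ for
all $i\in A$, and lower if $L_Aa(x_i)=a_i$ for all $i\in A$. For $a\in\R^I$, the upper contact set is
$\{i\in I:a_i=U_Ia(x_i)\}$. The lower contact set is defined in the same way using $L_I$.
\end{defn}

These functions are defined on all of $D$ because $J$ contains the index of every vertex of $D$.
Note that $U_Aa$ is the least concave function on $D$ whose value at $x_l$ is at least $y_l$ for all
$l\in A\cup J$. Its graph is the top of the hull of these points. For $a\in\R^A$ and $b\in\R^{A'}$,
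where $A,A'\subset I$, let
$$\Pi(a,b)=\big[(x_l,w_l)_{l\in J},\ (x_i,a_i)_{i\in A},\ (x_i,b_i)_{i\in A'}\big].$$

\begin{lem}\label{envelopes}
\textup{(i)} A vector $a\in\R^I$ has upper contact set $A$ if and only if $a|_A$ is upper and
$a_i<U_A(a|_A)(x_i)$ for all $i\in I\setminus A$. In that case $U_Ia=U_A(a|_A)$. The symmetric
statement holds for lower contact sets.

\textup{(ii)} If $a\in\R^A$ is upper and $b\in\R^{A'}$ is lower, then
$$\Pi(a,b)=\{(\xi,y):\xi\in D,\ L_{A'}b(\xi)\leq y\leq U_Aa(\xi)\}.$$
\end{lem}

\begin{proof}
(i) Suppose the upper contact set is $A$, and let $\lambda$ attain the maximum defining
$U_Ia(\xi)$. By concavity,
$$U_Ia(\xi)\geq\sum\lambda_lU_Ia(x_l)\geq\sum\lambda_ly_l=U_Ia(\xi).$$
So $\lambda_i=0$ for $i\in I\setminus A$. Hence $U_Ia=U_A(a|_A)$, and the two conditions follow.
Conversely, under these conditions the concave function $U_A(a|_A)$ lies above all of the data. It
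therefore equals $U_Ia$, and the contact set is $A$.

(ii) For $i\in A'$ we have
$b_i=L_{A'}b(x_i)\leq L_\emptyset(x_i)\leq U_\emptyset(x_i)\leq U_Aa(x_i)$. Thus the points
$(x_i,b_i)$ do not alter the top of the hull. Likewise the points $(x_i,a_i)$ do not alter the
bottom.
\end{proof}

\begin{defn}
For $A,A'\subset I$, let $\W(A,A')$ be the set of $(a,b)\in\R^A\times\R^{A'}$ such that
$$a\text{ is upper},\quad b\text{ is lower},\quad \Pi(a,b)\subset K_t,\quad V_r(\Pi(a,b))\leq v.$$
Put $\Cv=\Cv(t,w)=\W(I,I)\subset\R^I\times\R^I$.
\end{defn}

\begin{lem}\label{topbottom}
$G(t,w)=\sum_{A\subset I}|\W(A,I\setminus A)|$.
\end{lem}

\begin{proof}
Let $y\in\R^I$ and $i\in I$. The hull of the $n-1$ points other than $(x_i,y_i)$ has a chord
$[\alpha_i,\beta_i]$ above $x_i$, and this chord does not depend on $y_i$. We may therefore discard
the null set of $y$ for which $y_i\in\{\alpha_i,\beta_i\}$ for some $i$. Now
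$$U_Iy(x_i)=\max(y_i,\beta_i),\qquad L_Iy(x_i)=\min(y_i,\alpha_i).$$
For the remaining $y$, then, the upper and lower contact sets are disjoint, and their union consists
of those $i$ for which $y_i\notin[\alpha_i,\beta_i]$.

Suppose $y$ is counted by $G$, and let $A$ be its upper contact set. Its lower contact set is
$I\setminus A$, so $(y|_A,y|_{I\setminus A})\in\W(A,I\setminus A)$ by Lemma \ref{envelopes}(i).
Conversely, suppose $(y|_A,y|_{I\setminus A})\in\W(A,I\setminus A)$. By Lemma \ref{envelopes}(ii),
the upper contact set of $y$ contains $A$ and the lower one contains $I\setminus A$. Hence $y$ is
counted by $G$, and $A$ is determined by $y$.
\end{proof}

\begin{lem}\label{convex}
The set of all $(t,w,a,b)$ with $|t|\leq1$ and $(a,b)\in\Cv(t,w)$ is compact and convex.
\end{lem}

\begin{proof}
The inequality $U_Ia(x_i)\geq a_i$ always holds, so $a$ is upper exactly when $U_Ia(x_i)\leq a_i$
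for all $i\in I$. By \eqref{env} this is a system of weak linear inequalities in $(w,a)$. The same
applies to the condition that $b$ be lower. As $K_t$ is convex, $\Pi(a,b)\subset K_t$ amounts to
$$|w_l-tc(x_l)|\leq\rho(x_l),\qquad |a_i-tc(x_i)|\leq\rho(x_i),\qquad |b_i-tc(x_i)|\leq\rho(x_i)$$
for $l\in J$ and $i\in I$. These inequalities define a compact convex set. The condition on $V_r$ is
closed and convex by Theorem \ref{shadow}.
\end{proof}

The link between the last two lemmas is a formula for a Minkowski sum. Let $(e_i)_{i\in I}$ be the
standard basis of $\R^I$, and consider the squares
$$S_i=[-e_i,0]\times[0,e_i]\subset\R^I\times\R^I.$$

\begin{lem}\label{key}
Suppose $I\neq\emptyset$. For all $s\in[0,\infty)^I$,
$$\Big|\Cv+\sum_{i\in I}s_iS_i\Big|
=\sum_{A,A'\subset I}|\W(A,A')|\prod_{i\in I\setminus A}s_i\prod_{i\in I\setminus A'}s_i .$$
If $\Cv$ is empty, both sides are zero.
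\end{lem}

We postpone the proof to Section 5.

\begin{proof}[Proof of Proposition \ref{logconc}]
Extend $G$ by zero for $|t|>1$. We claim that $G$ is log-concave in $(t,w)$. If $I$ is empty, $G$ is
the indicator function of a convex set by Lemma \ref{convex}. Otherwise let $N$ be the cardinalityof $I$. In Lemma \ref{key}, the monomial $\prod_{i\in I}s_i$ arises exactly from the pairs with
$A'=I\setminus A$. By Lemma \ref{topbottom}, in the notation of Theorem \ref{AF},
\begin{equation}\label{identity}
G(t,w)=M(\Cv(t,w))
\end{equation}
when $\Cv(t,w)$ is nonempty, and $G(t,w)=0$ otherwise.

Let $\tau_0,\tau_1$ be two values of $(t,w)$ at which $G$ is positive, and put
$\tau=(1-\lambda)\tau_0+\lambda\tau_1$ with $0<\lambda<1$. Lemma \ref{convex} gives
$\Cv(\tau)\supset(1-\lambda)\Cv(\tau_0)+\lambda\Cv(\tau_1)$. So by Theorem \ref{AF},
$$G(\tau)^{1/N}\geq(1-\lambda)G(\tau_0)^{1/N}+\lambda G(\tau_1)^{1/N}
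\geq\big(G(\tau_0)^{1-\lambda}G(\tau_1)^{\lambda}\big)^{1/N}.$$
This proves the claim, and Theorem \ref{Prek} shows that $F_x$ is log-concave. Since $F_x$ is even,
$F_x(0)\geq\sqrt{F_x(1)F_x(-1)}=F_x(1)$. The last assertion follows from \eqref{fubini}.
\end{proof}

\subsection{Inverse symmetrization for vertical chords}

Throughout \S\S2.2--2.4 we assume
\begin{equation}\label{equal}
v=\infty,\qquad k\geq1,\qquad n\geq d+2,\qquad Q(K)=Q(K^\theta).
\end{equation}
Our aim is to show that the midpoint function $c$ is affine. Let $\eta_1,\ldots,\eta_n$ be
independent and uniform on $[-1,1]$. For generic $x$ put
\begin{equation}\label{lift}
z_i=\big(x_i,\ tc(x_i)+\rho(x_i)\eta_i\big),\qquad
\phi_x(t)=\Pb\big((z_1,\ldots,z_n)\in\Ev\big)=\frac{F_x(t)}{\prod_i2\rho(x_i)}.
\end{equation}

\begin{lem}\label{everyx}
For every generic $x$ we have $\delta^2\phi_x=0$.
\end{lem}

\begin{proof}
Fix $t$ and a generic $x$. Almost surely $z_1,\ldots,z_n$ are in general position in $\R^d$. By
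Carath\'eodory's theorem, each $z_i$ is then either outside the hull of the others or in the
interior of a simplex that they span. Both conditions survive small perturbations. By dominated
convergence, $\phi_x(t)$ is continuous in $x$ on the generic set.

Thus the integrand in \eqref{fubini} is continuous there. It is nonnegative by Proposition
\ref{logconc}, and its integral is zero by \eqref{equal}. Hence $\phi_x(0)=\phi_x(1)=\phi_x(-1)$
for every generic $x$.
\end{proof}

The next lemma will convert this equality into information about $c$.

\begin{lem}\label{seminorm}
Let $\xi_1,\ldots,\xi_m\in\R^{d-1}$, with repetitions allowed, and let $\xi$ be an interior point of
their hull. For $y\in\R^m$ let $\omega(y)$ be the length of the chord of
$[(\xi_1,y_1),\ldots,(\xi_m,y_m)]$ above $\xi$. Let $\gamma\in\R^m$, let $\mu$ be a finite measure on
$\R^m$ whose support is compact and contains $0$, and put
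$$h(t)=\int\omega(y+t\gamma)\,d\mu(y).$$
Then $\delta^2h\geq0$. If $\delta^2h=0$, there is an affine function taking the value $\gamma_l$ at
$\xi_l$ for every $l$.
\end{lem}

\begin{proof}
As in \eqref{env}, $\omega$ is the maximum minus the minimum of a compact family of linear forms, so
it is a seminorm. The function $\omega(y+\gamma)+\omega(y-\gamma)-2\omega(y)$ is therefore continuous
and nonnegative, and its integral is $\delta^2h$. If this is zero, the function vanishes at $y=0$,
which means $\omega(\gamma)=0$.

The top of $[(\xi_1,\gamma_1),\ldots,(\xi_m,\gamma_m)]$ minus its bottom is then a nonnegative
concave function that vanishes at an interior point. It must vanish identically. So the top is both
concave and convex, and is the required affine function.
\end{proof}

\subsection{Identifying the midpoints in dimensions $d\geq3$}

When $d\geq3$, the frozen coordinates can be chosen so that every vertex condition but one is
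redundant.

\begin{prop}\label{high}
If $d\geq3$ and \eqref{equal} holds, then $c$ is affine.
\end{prop}

\begin{proof}
Let $x_2,\ldots,x_n\in\Omega$ be in general position and in convex position. Choose $x_1$ in the
interior of their hull so that $x$ is generic. The points $z_2,\ldots,z_n$ of \eqref{lift} are
always vertices. The chord of their hull above $x_1$ lies in $K_t$, by convexity. Integrating in
$\eta_1$ first gives
$$\phi_x(t)=1-\frac{h(t)}{2\rho(x_1)},$$
where $h$ is as in Lemma \ref{seminorm}, with $\gamma=(c(x_l))_{l\geq2}$ and with $\mu$ the law of
$(\rho(x_l)\eta_l)_{l\geq2}$. By Lemmas \ref{everyx} and \ref{seminorm}, $c$ agrees with an affine
function on $\{x_2,\ldots,x_n\}$.

Now let $\xi$ lie in the open segment between two points $\xi_0,\xi_1$ of $\Omega$. Choose a
$(d-1)$-dimensional simplex in $\Omega$ having $\xi_0$ and $\xi_1$ among its $d$ vertices. Let
$\alpha$ be the affine function equal to $c$ at these vertices. Since $d-1\geq2$, the point $\xi$ is
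on the boundary of the simplex. So there are points $\xi'\in\Omega$ arbitrarily near $\xi$ that lie
outside the simplex and on none of the hyperplanes spanned by its facets. When $\xi'$ is near enough
to $\xi$, it and the $d$ vertices are in general position and in convex position.

These $d+1$ points can be extended to $n-1$ points of $\Omega$ with the same two properties: add
points one at a time, each chosen generically just beyond the centroid of a facet of the current
hull. The first paragraph now gives $c(\xi')=\alpha(\xi')$. Letting $\xi'\to\xi$ yields
$c(\xi)=\alpha(\xi)$. Thus $c$ is affine on every segment in $\Omega$.
\end{proof}

\subsection{Identifying the midpoints, part II: the plane}

On a line, only two of the $x_i$ can be vertices of $D$. Instead we merge all but three of the
frozen coordinates, at widely separated scales. In the limit, the conditions on the merged points no
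longer involve $t$.

\begin{prop}\label{plane}
If $d=2$ and \eqref{equal} holds, then $c$ is affine.
\end{prop}

\begin{proof}
Fix $\xi_0<\xi_1<\xi_2<\xi_3$ in $\Omega$. For small $\epsilon>0$ take
$$x_i=\xi_i\quad(i=1,2,3),\qquad x_i=\xi_0+\epsilon^{\,n+1-i}\quad(4\leq i\leq n).$$
Then $x_4<\cdots<x_n<x_1<x_2<x_3$. Let $\zeta_i\in K_t$ be the limit of the point $z_i$ of
\eqref{lift} as $\epsilon\to0$. For $i\geq4$ we have
$\zeta_i=(\xi_0,tc(\xi_0)+\rho(\xi_0)\eta_i)$.

The points $z_3$ and $z_4$ are always vertices. Any other $z_i$ is a vertex exactly when it lies
outside the chord $\Gamma_i$ of $[z_l:l\neq i]$ above $x_i$. This chord is the hull of the points at
which the segments $[z_l,z_{l'}]$ with $x_l<x_i<x_{l'}$ cross the vertical line through $x_i$. If
$i\geq5$, such a crossing point gives $z_{l'}$ the weight
$$\frac{x_i-x_l}{x_{l'}-x_l}\leq\frac{x_i-\xi_0}{x_{l'}-\xi_0}=O(\epsilon).$$
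So $\Gamma_i$ converges to $[\zeta_4,\ldots,\zeta_{i-1}]$. If $i=1$ or $2$, then $\Gamma_i$ converges
to the chord of $[\zeta_l:l\neq i]$ above $\xi_i$. In either case $\zeta_i$ is almost surely not an
endpoint of the limiting chord.

Let $R$ be the event that $\eta_i\notin[\min_{4\leq l<i}\eta_l,\max_{4\leq l<i}\eta_l]$ for every $i$
with $5\leq i\leq k$. For $i=1,2$ let $E_i$ be the event that $\zeta_i\in[\zeta_l:l\neq i]$. By
dominated convergence $\phi_x(t)$ tends to
$$\phi(t)=\begin{cases}
\Pb(R)-\Pb(R\cap E_1),&k=1,\\
\Pb(R)-\Pb(R\cap E_1)-\Pb(R\cap E_2)+\Pb(R\cap E_1\cap E_2),&k\geq2.
\end{cases}$$
Lemma \ref{everyx} gives $\delta^2\phi=0$. We examine the terms separately.

The event $R$ does not depend on $t$. The event $E_1\cap E_2$ says that neither $\zeta_1$ nor
$\zeta_2$ is an extreme point of $[\zeta_1,\ldots,\zeta_n]$. Equivalently, both lie in the (possibly
degenerate) triangle $[\zeta_3,\ldots,\zeta_n]\subset K_t$. The chords of this triangle above $\xi_1$
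and $\xi_2$ have lengths that are fixed multiples of $\max_{l\geq4}\eta_l-\min_{l\geq4}\eta_l$.
Integrating in $\eta_1$ and $\eta_2$ first shows that $\Pb(R\cap E_1\cap E_2)$ does not depend on $t$
either.

For $i=1,2$, integration in $\eta_i$ gives $\Pb(R\cap E_i)=h_i(t)/(2\rho(\xi_i))$. Here $h_i(t)$ is
the expectation of $\one_R$ times the length of the chord of $[\zeta_l:l\neq i]$ above $\xi_i$. This
is a function of the kind considered in Lemma \ref{seminorm}. The entries of $\gamma$ are the values
of $c$ at the abscissas of these $\zeta_l$, and $\mu$ is the distribution of their heights at $t=0$,
restricted to $R$. The support of $\mu$ contains $0$, because $R$ occurs whenever
$\eta_4<\cdots<\eta_n$.

Hence $\delta^2h_1\geq0$ and $\delta^2h_2\geq0$, and $\delta^2\phi=0$ forces $\delta^2h_1=0$. By
Lemma \ref{seminorm}, $c$ agrees with an affine function on $\{\xi_0,\xi_2,\xi_3\}$. These are three
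arbitrary points of $\Omega$, so $c$ is affine.
\end{proof}

\subsection{Proof of Proposition \ref{goal}}

If $K$ and $K'$ have the same volume, then $|Q(K)-Q(K')|\leq n|K\Delta K'|/|K|$. For convex bodies,
convergence in the Hausdorff metric implies convergence in measure. So Proposition \ref{logconc} and
Theorem \ref{Gross} give $Q(K)\leq Q(K^*)$ for every convex body.

Now suppose that $v=\infty$, $k\geq1$, $n\geq d+2$ and $Q(K)=Q(K^*)$. By affine invariance we may
assume that the uniform distribution on $K$ has mean zero and identity covariance matrix. For every
direction $\theta$,
$$Q(K)\leq Q(K^\theta)\leq Q(K^*)=Q(K),$$
so \eqref{equal} holds. By Propositions \ref{high} and \ref{plane}, the midpoint function $c$ for
this direction is affine. The skew reflection
$$\sigma_\theta(x,y)=(x,2c(x)-y)$$
is then an affine map that preserves $K$ and Lebesgue measure. It preserves the mean, so it is
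linear, and it preserves the covariance, so it is orthogonal. It fixes a hyperplane and sends
$\theta$ to $-\theta$. Hence it is the orthogonal reflection in $\theta^\perp$. These reflections
generate the orthogonal group, and so $K$ is a ball. \qed

\section{The number of vertices}

Allowing $k<n$ in Section 2 gives access to the distribution of $f_0$.

\begin{proof}[Proof of Theorem \ref{momthm}]
Take $v=\infty$. The sample points are almost surely distinct, so $\binom{f_0}{k}$ counts the
$k$-element sets of indices all of whose points are vertices. By exchangeability,
$$\Ex\binom{f_0}{k}=\binom nk Q(K).$$
The right side is affine invariant, and Proposition \ref{goal} applies.
\end{proof}

Since $(1+s)^{f_0}=\sum_k\binom{f_0}{k}s^k$, it follows that for $n\geq d+2$ and every $\beta>0$,
ellipsoids are the only maximizers of $\Ex\,e^{\beta f_0}$.

\section{Small hulls and holes}

We now make use of the parameter $v$.

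\begin{proof}[Proof of Theorem \ref{jointthm}]
The probability in the statement is $Q(K)$, so this is the first assertion of Proposition
\ref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{holethm}]
The expected number of $m$-holes, $H(K)$, is affine invariant, so we may assume $|K|=1$. If $m=n$,
then $H=p_n$ and Theorem \ref{mainthm} applies. Suppose $m<n$. Put $X=|[Z_1,\ldots,Z_m]|$, let $T$ be
the event that $Z_1,\ldots,Z_m$ are in convex position, and set
$\psi_K(v)=\Pb(T\cap\{X\leq v\})$. Then
$$H(K)=\binom nm\Ex\big[\one_T(1-X)^{n-m}\big]
=\binom nm\int_0^1(n-m)(1-v)^{n-m-1}\psi_K(v)\,dv .$$
Theorem \ref{jointthm}, applied to $m$ points with $k=m$ and $r=d$, gives $\psi_K\leq\psi_{K^*}$.
Hence $H(K)\leq H(K^*)$.

If equality holds, then $\psi_K=\psi_{K^*}$ almost everywhere on $(0,1)$. Suppose first that
$m\geq d+2$. As $X<1$ almost surely, letting $v\uparrow1$ gives $p_m(K)=p_m(K^*)$. Suppose next that
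$m=d+1$. Then $\psi_K$ is the distribution function of $X$, so $\Ex X$ is the same for $K$ and $K^*$.
Among $d+2$ points in general position at most one lies in the hull of the others, whence
$p_{d+2}(K)=1-(d+2)\Ex X=p_{d+2}(K^*)$. In both cases $K$ is an ellipsoid by Theorem \ref{mainthm}.
\end{proof}

\section{The volume of the Minkowski sum}

It remains to prove Lemma \ref{key}. We keep the notation of \S2.1, with $x$, $t$ and $w$ fixed. For
$a,b\in\R^I$ define $\hat a,\check b\in\R^I$ by
$$\hat a_i=U_Ia(x_i),\qquad \check b_i=L_Ib(x_i).$$
Then $\hat a\geq a$ and $U_I\hat a=U_Ia$, so $\hat a$ is upper. If $a'\geq a$ is upper, then
$U_Ia'\geq U_Ia$ and hence $a'\geq\hat a$. Thus $\hat a$ is the least upper vector above $a$. In the
same way, $\check b$ is the greatest lower vector below $b$.

\begin{lem}\label{member}
A pair $(a,b)$ belongs to $\Cv+\sum_is_iS_i$ if and only if
$$(\hat a,\check b)\in\Cv,\qquad \hat a-a\leq s,\qquad b-\check b\leq s.$$
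\end{lem}

\begin{proof}
Membership means that there is $(a',b')\in\Cv$ with $0\leq a'-a\leq s$ and $0\leq b-b'\leq s$. If the
three conditions hold, we can take $(a',b')=(\hat a,\check b)$.

Conversely, given such a pair $(a',b')$, we have $a\leq\hat a\leq a'$ and $b'\leq\check b\leq b$.
This gives the two inequalities. By Lemma \ref{envelopes}(ii) it also gives
$\Pi(\hat a,\check b)\subset\Pi(a',b')\subset K_t$. Intrinsic volumes are nondecreasing under
inclusion, so $V_r(\Pi(\hat a,\check b))\leq v$. Therefore $(\hat a,\check b)\in\Cv$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
Partition $\Cv+\sum_is_iS_i$ according to the upper contact set $A$ of $a$ and the lower contact set
$A'$ of $b$. For a pair $(a,b)$ with these contact sets, Lemma \ref{envelopes} gives
$$U_I\hat a=U_A(a|_A),\qquad L_I\check b=L_{A'}(b|_{A'}),\qquad
\Pi(\hat a,\check b)=\Pi(a|_A,b|_{A'}).$$
By Lemmas \ref{envelopes}(i) and \ref{member}, the part indexed by $(A,A')$ therefore consists of
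exactly those $(a,b)$ for which $(a|_A,b|_{A'})\in\W(A,A')$ and
\begin{align*}
0&<U_A(a|_A)(x_i)-a_i\leq s_i &&\text{for }i\in I\setminus A,\\
0&<b_i-L_{A'}(b|_{A'})(x_i)\leq s_i &&\text{for }i\in I\setminus A'.
\end{align*}
Once $(a|_A,b|_{A'})$ is fixed, each remaining coordinate $a_i$ or $b_i$ ranges freely over an
interval of length $s_i$. By Fubini's theorem this part has volume
$$|\W(A,A')|\prod_{i\in I\setminus A}s_i\prod_{i\in I\setminus A'}s_i .$$
Summing over $A$ and $A'$ gives the formula. The argument does not require $\Cv$ to be nonempty.
\end{proof}

\end{document}
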